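\documentclass[a4paper,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mcl}{\mathcal}
\newcommand{\td}{\tilde}
\newcommand{\ov}{\overline}
\newcommand{\W}{\mathcal{W}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Lyapunov exponents for the Anderson model]{Lyapunov exponents, shape theorems and localization for the Anderson model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Anderson Hamiltonian on $\Z^d$, $d\ge2$, for an i.i.d.\ potential with a bounded density and a finite moment of some positive order. Below the spectrum, its Green function decays according to the Lyapunov norm of a random walk in random potential. We construct this exponent $\alpha_E$ at every energy $E$, for any strength of the disorder. It is locally H\"older continuous in $E$, and is non-zero exactly in the region of fractional-moment localization. Almost surely, every eigenfunction satisfies $|\psi(x)|=\exp(-\alpha_E(x)+o(|x|))$, where $E$ is its eigenvalue. The localization length is therefore well defined, and diverges at least like a power at any mobility edge. Moreover, one exponentially decaying eigenfunction forces dynamical localization around its eigenvalue. We also find the exponential profile of a localized wave packet.
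\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(V(x))_{x\in\Z^d}$, $d\ge2$, be independent real random variables with a common distribution, and let $H$ be the Anderson Hamiltonian on $\ell^2(\Z^d)$,
$$
Hf(x)=-\sum_{y\sim x}f(y)+V(x)f(x).
$$
Its spectrum is almost surely a deterministic set $\Sigma$. Our only assumption is that
\begin{itemize}
\item[(H)] $V(0)$ has a bounded density, and $\E[|V(0)|^\tau]<+\infty$ for some $\tau>0$.
\end{itemize}
For $\Im z>0$, we define
$$
G_z(x,y)=\langle\delta_x,(H-z)^{-1}\delta_y\rangle,\qquad a_z(x,y)=-\log|G_z(x,y)|.
$$
A real energy $E$ is called \emph{regular} if each $G_{E+i\eta}(x,y)$ converges in probability as $\eta\downarrow0$. The limit then defines $G_E$ and $a_E$. Stieltjes transforms have boundary values almost everywhere, so Lebesgue almost every $E$ is regular, with almost sure convergence. Points with $\Im z>0$ are also called regular.

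Suppose for a moment that $E\le\inf\Sigma$, that is, $V-E\ge2d$. Then $G_E(x,y)$ is a sum of positive weights over paths, and $G_E(x,y)/G_E(y,y)$ is the probability that a random walk killed by the potential $\log((V-E)/2d)$ travels from $x$ to $y$. Discarding the paths that miss an intermediate point gives a triangle inequality. On this basis, \cite{zer} and \cite{mou} prove that $a_E(0,x)$ is asymptotic to a deterministic norm, the \emph{Lyapunov norm}, with optimal conditions in \cite{mou}.

The energies that matter for localization lie inside the spectrum. There the path expansion has terms of both signs, and in general diverges. The theory of localization gives upper bounds on Green functions and eigenfunctions. It leaves open whether these have an exact rate of decay, the inverse of which would be the localization length. Our first result is that the Lyapunov exponent exists at all energies.

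\begin{thm}[Lyapunov exponent]\label{t:shape}
There is a deterministic family $(\alpha_z)_{\Im z\ge0}$ of semi-norms on $\R^d$, each of which is a norm or is identically zero, with the following properties.
\begin{enumerate}
\item For every regular $z$, almost surely,
$$
a_z(0,x)=\alpha_z(x)+o(|x|)\qquad(|x|\to+\infty).
$$
\item For $z,z'$ in any bounded set, there exist $C,\theta>0$, depending on this set but not on $z,z'$ or $x$, such that
$$
|\alpha_z(x)-\alpha_{z'}(x)|\le C|z-z'|^\theta|x|.
$$
\end{enumerate}
\end{thm}

The exponent $\alpha_z$ is a quenched quantity. Localization is usually expressed through an annealed one. For $\Im z>0$, let $\xi(z)$ be the smallest $\xi\ge2$ such that
\begin{equation}\label{defxi}
\E\big[|G_z(0,x)|^{1/2}\big]\le\xi\,e^{-|x|/\xi}\qquad\text{for all }x\in\Z^d,
\end{equation}
where $|\cdot|$ is the supremum norm. By the Combes--Thomas estimate, $\xi$ is locally bounded on the open upper half-plane. The region of localization in the sense of \cite{am} is
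$$
\mcl L=\Big\{E\in\R:\sup_{0<\eta\le1}\xi(E+i\eta)<+\infty\Big\}.
$$
The spectrum in $\mcl L$ is almost surely pure point \cite{sw,am}. At large disorder, $\mcl L=\R$.

\begin{thm}[Positivity and localization]\label{t:loc}
Let $e_1$ be the first coordinate vector.
\begin{enumerate}
\item On any bounded subset of $\{\Im z>0\}$, there exist $C,\theta>0$ such that
$$
2\,\xi(z)^{-1}\le\alpha_z(e_1)\le C\,\xi(z)^{-\theta}.
$$
\item One has $\mcl L=\{E\in\R:\alpha_E\ne0\}$.
\item Every $E\in\mcl L$ is regular. For $E$ in a compact subset of $\mcl L$, there exist $C,c>0$, depending on this subset, such that for all $x$,
$$
\P\big[|a_E(0,x)-\alpha_E(x)|>|x|^{4/5}\big]\le Ce^{-|x|^c}.
$$
\end{enumerate}
\end{thm}

We next turn to eigenfunctions. The following statement holds site by site, with no averaging over $x$, although the eigenfunctions oscillate.

\begin{thm}[Shape theorem for eigenfunctions]\label{t:eig}
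With probability one, every eigenfunction $\psi\in\ell^2(\Z^d)$ of $H$ vanishes nowhere and satisfies
$$
-\log|\psi(x)|=\alpha_E(x)+o(|x|)\qquad(|x|\to+\infty),
$$
where $E$ is its eigenvalue. If $E\in\mcl L$, then the error is $O(|x|^{4/5})$.
\end{thm}

\begin{thm}[Shape theorem for wave packets]\label{t:wave}
Let $I$ be a bounded open interval that meets $\Sigma$, with $\ov I\subseteq\mcl L$. With probability one,
$$
-\log\sup_{t\in\R}\big|\langle\delta_x,e^{-itH}\1_I(H)\delta_0\rangle\big|=\inf_{E\in I\cap\Sigma}\alpha_E(x)+o(|x|)\qquad(|x|\to+\infty).
$$
\end{thm}

\begin{rem}
By Theorem~\ref{t:eig}, $1/\alpha_E(e_1)$ is the localization length of the eigenfunctions along a coordinate axis. If $E_c$ is a mobility edge, meaning a boundary point of $\mcl L$, then Theorems~\ref{t:shape} and~\ref{t:loc} give
$$
1/\alpha_E(e_1)\ge c\,|E-E_c|^{-\theta}
$$
near $E_c$. In this sense, any Anderson transition on $\Z^d$ is continuous.
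\end{rem}

\begin{rem}
For general Schr\"odinger operators, a basis of exponentially decaying eigenfunctions does not imply dynamical localization \cite{rjls}. Here, with probability one, an eigenfunction that decays exponentially along just one sequence of sites has its eigenvalue in the open set $\mcl L$. Theorem~\ref{t:wave} then applies around this eigenvalue. In particular, if $H$ is exponentially localized in an interval $J$, then $\1_{J\setminus\mcl L}(H)=0$ almost surely.
\end{rem}

\begin{rem}
If $E_0=\inf\Sigma$ is finite, then $E_0$ is regular, by dominated convergence in the path expansion, and $\alpha_{E_0}$ is the norm of \cite{zer,mou}. That norm is thus the limit of the decay rates of the eigenfunctions at the bottom of the spectrum.
\end{rem}

\begin{rem}
We do not determine the set $\mcl L$, and we do not prove that the spectrum outside $\mcl L$ is continuous. The exponent $\theta$ comes from a compactness argument and is not explicit. The proofs use the density of the potential in an essential way.
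\end{rem}

Let us describe the method. Up to logarithmic errors, $a_z$ behaves like a first-passage time, for three reasons.
\begin{enumerate}
\item The ratio $G(x,w)G(w,y)/G(x,y)$ is, up to sign, the logarithmic derivative of a M\"obius function of $V(w)$. It is therefore rarely large, which gives an approximate triangle inequality.
\item The Wronskian of $G(x,\cdot)$ and $G(\cdot,y)$ is the same on every cut between $x$ and~$y$. This produces approximate geodesics.
\item The same conservation law shows that a layer between two level sets of $a_z(0,\cdot)$ remains costly to cross when the potential is changed outside of it.
\end{enumerate}
The hardest step is the upper bound in part (1) of Theorem~\ref{t:loc}. Near a mobility edge we have no decorrelation estimate, and we must rule out that $G_z$ decays in some random directions only. We do so by applying Reimer's inequality to the layers in~(3).

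\medskip

\noindent\textbf{Related works.} For non-negative potentials, Lyapunov norms and shape theorems go back to Sznitman \cite{sznit} in the continuum, and to \cite{zer,mou} on the lattice. In dimension one and on strips, transfer matrices define Lyapunov exponents at all energies \cite{cl}; their H\"older continuity is due to Le Page \cite{lp}. Lower bounds on eigenfunctions in a strip are studied in \cite{gs}. We know of no earlier proof that an exact rate exists inside the spectrum on $\Z^d$, $d\ge2$, even at large disorder.

The closest results to part (2) of Theorem~\ref{t:loc} are those of \cite{asfh,gk1,gk2,gk3}. They characterize the localized region by finite-volume conditions, or by averaged bounds on Green functions, transport or eigenfunction correlations. Lower bounds on the divergence of a length defined by finite-size scaling appear in \cite{ccfs}. These results do not concern the almost sure rate of decay, which could a priori stay positive when averaged bounds fail. Recently, pure point spectrum at every disorder was announced for the uniform law in $d=2$ \cite{oa}, and edge localization was obtained for Bernoulli potentials in all dimensions \cite{llz}. Theorem~\ref{t:eig} covers the first model but not the second; we use neither result.

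Several tools are borrowed. Rank-one formulas and spectral averaging are standard \cite{sw,am,aw}. Section~\ref{s:shape} follows the pattern of \cite{cd,boi}. Proposition~\ref{p:crit} is a fractional-moment version of the starting criterion of \cite{gk1}, for which we give a short proof with control of the length. Disjoint occurrence is classical in first-passage percolation \cite{kes}. Section~\ref{s:rate} adapts ideas of \cite{tal,alex,bur}.

\medskip

\noindent\textbf{Organization of the paper.} Section~\ref{s:metric} contains the basic estimates, and section~\ref{s:shape} the shape theorem at a fixed energy. After the criterion of section~\ref{s:crit}, we compare quenched and annealed decay in section~\ref{s:comp}, and bound the rate of convergence in section~\ref{s:rate}. Theorems~\ref{t:shape} and~\ref{t:loc} are completed in section~\ref{s:cont}, and Theorems~\ref{t:eig} and~\ref{t:wave} are proved in section~\ref{s:eig}. Section~\ref{s:strip} treats the strip.

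\medskip

\noindent\textbf{Notations.} We write $B(x,r)=\{y\in\Z^d:|y-x|\le r\}$ and $B_r=B(0,r)$. We fix an arbitrarily large open half-disc $U=\{|z|<z_*,\ \Im z>0\}$. The constants $C,c>0$ depend only on $d$, $z_*$ and the law of $V(0)$, and may change from line to line. For $\Lambda\subseteq\Z^d$, we let $H^\Lambda$ be the restriction of $H$ to $\ell^2(\Lambda)$, $G^\Lambda$ its Green function extended by zero, and $a^\Lambda=-\log|G^\Lambda|$. These kernels are symmetric. The index $z$ is often dropped.

\section{An approximate metric}\label{s:metric}

We use the a priori bound of the fractional-moment method (see \cite{am,asfh} or \cite[Chapter~8]{aw}): for $0<s<1$, $z\in U$ and any $\Lambda$,
\begin{equation}\label{apriori}
\E\big[|G^\Lambda(x,y)|^s\ \big|\ (V(u))_{u\ne x,y}\big]\le C_s.
\end{equation}
We also need two identities. The first is the resolvent identity: for $x\in\Lambda$,
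\begin{equation}\label{resolv}
G(x,y)=G^\Lambda(x,y)+\sum_{u\in\Lambda,\ u'\notin\Lambda,\ u\sim u'}G^\Lambda(x,u)\,G(u',y).
\end{equation}
The second is Green's formula. For a finite $D\subseteq\Lambda$ and functions $f,g$ on $\Lambda$,
\begin{equation}\label{green}
\begin{split}
\W_D(f,g)&:=\sum_{u\in D,\ u'\in\Lambda\setminus D,\ u\sim u'}\big(f(u)g(u')-f(u')g(u)\big)\\
&\phantom{:}=\sum_{u\in D}\big(g\,(H^\Lambda-z)f-f\,(H^\Lambda-z)g\big)(u).
\end{split}
\end{equation}
In particular, $\W_D(G^\Lambda(x,\cdot),G^\Lambda(\cdot,y))=G^\Lambda(x,y)$ when $x\in D$ and $y\notin D$.

\begin{lem}\label{l:basic}
For $z\in U$, $\Lambda\subseteq\Z^d$, $x,y,w\in\Lambda$ and $T\ge1$,
\begin{equation}\label{glue}
\P\big[|G^\Lambda(x,w)G^\Lambda(w,y)|>T|G^\Lambda(x,y)|\big]\le C/T.
\end{equation}
If $x=y$ or $x\sim y$, then
\begin{equation}\label{near}
\P\big[|G^\Lambda(x,y)|<1/T\big]\le CT^{-c}.
\end{equation}
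\end{lem}

\begin{proof}
Write $G$ for $G^\Lambda$, $G^\circ$ for $G^{\Lambda\setminus\{w\}}$, and $v=V(w)$. Set
$$
\sigma=z+\sum_{u\sim w,\ u'\sim w}G^\circ(u,u'),\qquad\phi(x)=\1_{\{x=w\}}+\sum_{u\sim w}G^\circ(x,u).
$$
These quantities do not depend on $v$, and the Schur complement formula gives
\begin{equation}\label{schur}
G(x,y)=G^\circ(x,y)+\frac{\phi(x)\phi(y)}{v-\sigma},\qquad G(x,w)=\frac{\phi(x)}{v-\sigma}.
\end{equation}
Assume that $G^\circ(x,y)\ne0$, and let $\zeta=\sigma-\phi(x)\phi(y)/G^\circ(x,y)$. Then
\begin{equation}\label{mobius}
G(x,y)=G^\circ(x,y)\,\frac{v-\zeta}{v-\sigma},\qquad
\frac{G(x,w)G(w,y)}{G(x,y)}=\frac1{v-\sigma}-\frac1{v-\zeta}.
\end{equation}
If $G^\circ(x,y)=0$, then $G(x,w)G(w,y)=G(x,y)/(v-\sigma)$. In both cases, \eqref{glue} follows from the bound on the density of $v$.

By (H) and \eqref{apriori}, $\P[|v-\sigma|>T]\le CT^{-c}$. Since $G(w,w)=1/(v-\sigma)$, this proves \eqref{near} on the diagonal. With the first identity in \eqref{mobius}, it also gives
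$$
\P\big[|G^\circ(x,y)|>T^2|G(x,y)|\big]\le CT^{-c}.
$$
For $x\sim y$, we use this to remove, one at a time, the neighbours of $x$ other than $y$. In the remaining set $\Lambda'$, one has $G^{\Lambda'}(x,y)=G^{\Lambda'}(y,y)/(V(x)-z)$, and \eqref{near} follows from the diagonal case.
\end{proof}

Letting $\Im z$ tend to $0$, we see that \eqref{resolv}, \eqref{glue}, \eqref{near} and the unconditional form of \eqref{apriori} also hold at regular real energies in $\ov U$, for $\Lambda$ finite or equal to $\Z^d$.

Let $z\in\ov U$ be regular and $m(x)=\E[a(0,x)]$. Applying the lemma along a path, and \eqref{apriori} for the negative part, we see that $a(0,x)$ is finite and that
\begin{equation}\label{mean}
\|a(0,x)\|_{L^p}\le C_p(1+|x|)\quad(p<\infty),\qquad m(x+y)\le m(x)+m(y)+C_0.
\end{equation}
By Fekete's lemma, we can define
\begin{equation}\label{deftd}
\td\alpha_z(x)=\lim_{n\to\infty}\frac{m(nx)}n\le m(x)+C_0.
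\end{equation}
This function is non-negative by \eqref{apriori}, and extends to a semi-norm on $\R^d$ bounded by $C|\cdot|$. Its kernel is a subspace invariant under the symmetries of the lattice, hence is $\{0\}$ or $\R^d$. For $z\in U$, we set $\alpha_z=\td\alpha_z$. On the real line, $\alpha$ will be defined by continuity in section~\ref{s:cont}.

Let $Q$ be a box, $\Lambda$ be $Q$ or $\Z^d$, and $\kappa\ge1$. We say that $a^\Lambda$ is a \emph{$\kappa$-metric on $Q$} if for all $x,y,w\in Q$,
\begin{gather*}
-\kappa\le a^\Lambda(x,y)\le a^\Lambda(x,w)+a^\Lambda(w,y)+\kappa,\\
a^\Lambda(x,y)\le\kappa\quad\text{when }x=y\text{ or }x\sim y.
\end{gather*}
In this case $a^\Lambda(x,y)\le2d\kappa(1+|x-y|)$, and moving one argument to a neighbouring site changes $a^\Lambda$ by at most $2\kappa$. A union bound gives
\begin{equation}\label{kmetric}
\P[a^\Lambda\text{ is not a $\kappa$-metric on }Q]\le C|Q|^3e^{-c\kappa}.
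\end{equation}

\begin{lem}\label{l:finite}
Let $z\in U$, $n\ge\xi(z)$ and $\Lambda=B_{n^3}$. With probability at least $1-Ce^{-c\log^2n}$, one has $|a(0,y)-a^\Lambda(0,y)|\le1$ for all $y\in B_n$.
\end{lem}

\begin{proof}
By \eqref{resolv}, \eqref{defxi}, \eqref{apriori} and the Cauchy--Schwarz inequality,
$$
\E\big[|G(y,0)-G^\Lambda(y,0)|^{1/4}\big]\le Ce^{-n^2/3}.
$$
With the stated probability, these differences are thus at most $e^{-n^2}$, while $|G(0,y)|\ge e^{-Cn\log^2n}$ by \eqref{kmetric}.
\end{proof}

\section{Shape theorem at a regular energy}\label{s:shape}

In this section, we pass from the mean of $a$ to its typical value. No localization is assumed.

\begin{prop}\label{p:shape}
Let $z\in\ov U$ be regular. Then $a(0,x)=\td\alpha_z(x)+o(|x|)$ almost surely, and
\begin{equation}\label{unif}
\frac1n\max_{x,y\in B_n}|a(x,y)-\td\alpha_z(y-x)|\xrightarrow[n\to+\infty]{\text{prob.}}0.
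\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1.} Let $\omega(w)$ be the smallest number at least $1$ such that $a(w,y)\le\omega(w)$ when $y=w$ or $y\sim w$, and such that for all $x,y$,
\begin{align*}
a(x,y)&\le a(x,w)+a(w,y)+\omega(w)+(2d+1)\log(2+|x-w|+|y-w|),\\
a(w,y)&\ge-\omega(w)-(2d+1)\log(2+|y-w|).
\end{align*}
Summing the bounds of section~\ref{s:metric} over $x$ and $y$ shows that $\omega(w)$ has an exponential tail. Both $a$ and $\omega$ are translation-covariant functions of $V$.

For any points $x_0,\ldots,x_k$, with $\ell=\sum_i|x_{i+1}-x_i|$, we claim that
\begin{equation}\label{chain}
a(x_0,x_k)\le\sum_{i<k}\big(a(x_i,x_{i+1})+\omega(x_i)\big)+Ck\log(2+\ell/k).
\end{equation}
Indeed, merge consecutive pieces in pairs, and repeat until one piece is left. Each intermediate point is used once. Round $j\ge1$ has at most $2^{1-j}k$ mergers, so by concavity its logarithmic terms add up to at most $C2^{-j}k\log(2+2^j\ell/k)$. Summing over $j$ gives \eqref{chain}.

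\emph{Step 2.} Fix $x\in\Z^d\setminus\{0\}$ and $A>0$. For integers $n<n'$, let
$$
b_A(n,n')=\min\ \sum_{i<k}\big(a(n_ix,n_{i+1}x)_++\omega(n_ix)+A\big),
$$
where the minimum is over all subdivisions $n=n_0<\cdots<n_k=n'$. This process is subadditive, integrable and ergodic. By Kingman's theorem, $b_A(0,n)/n$ converges almost surely to a constant. By \eqref{chain},
$$
b_A(0,n)-\omega(0)-A\le a(0,nx)_+\le b_A(0,n)+\eps_An,
$$
where $\eps_A=\sup_{0<t\le1}\big(Ct\log(2+|x|/t)-At\big)$ tends to $0$ as $A\to\infty$. The negative part of $a(0,nx)$ is $O(\log n)$. Hence $a(0,nx)/n$ converges almost surely to a constant, which equals $\td\alpha_z(x)$ by \eqref{mean}.

\emph{Step 3.} By \eqref{chain}, $a(x,y)\le C\sum_{w\in\gamma}\omega(w)$ for every nearest-neighbour path $\gamma$ from $x$ to $y$. Let $x,y\in B_n$ with $|x-y|\le\eps n$, where $1/n\le\eps\le1$. Choose a uniform point in $B(x,\eps n)$, and join it to $x$ and to $y$ by lattice approximations of segments. The resulting path stays in $B(x,\eps n)$, and visits $w$ with probability at most
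$$
C(1+|w-x|)^{1-d}+C(1+|w-y|)^{1-d}.
$$
Averaging over the path and using H\"older's inequality, we get
\begin{equation}\label{morrey}
a(x,y)\le C\sqrt\eps\,n\,\Big(n^{-d}\sum_{w\in B_{2n}}\omega(w)^{2d}\Big)^{1/2d}.
\end{equation}
The last factor converges almost surely to a constant, by the ergodic theorem. Also, $\max_{B_n}\omega=O(\log n)$ almost surely.

We may therefore replace the arguments of $a$ by nearby points of $\lfloor\eps n\rfloor\Z^d\cap B_n$, at a cost of $C\sqrt\eps\,n$ for large $n$. There are boundedly many such points. Step~2 applies almost surely to the pairs containing the origin, and in probability to all pairs, by stationarity. We conclude by letting $\eps$ tend to $0$.
\end{proof}

\section{A criterion for localization}\label{s:crit}

We show here that decay across one annulus, with a fixed probability, bounds the length $\xi$. The idea is to use a moment of order $1/\log L$, which turns powers of $L$ into constants.

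\begin{prop}\label{p:crit}
There exist $K,L_0,p_0>0$ with the following property. Let $z\in\ov U$ be regular, and let $L\ge L_0$ be an integer such that
\begin{equation}\label{crit}
\P\big[|G_z(u,w)|\le L^{-K}\text{ whenever }|u|\le L\text{ and }2L\le|w|\le3L\big]\ge1-p_0.
\end{equation}
Then $\xi(z')\le CL$ for every $z'\in U$ with $|z'-z|\le L^{-K}$.
\end{prop}

\begin{proof}
Call $i\in L\Z^d$ \emph{good} if
$$
|G_{z'}^{B(i,2L)}(u,w)|\le L^{11d-K}\quad\text{whenever }|u-i|\le L\text{ and }|w-i|=2L,
$$
and \emph{bad} otherwise. By \eqref{apriori}, the operator norms of $G_z^{B_{2L}}$ and $G_{z'}^{B_{2L}}$ are at most $L^{5d}$ with probability at least $1-CL^{-d/2}$. On this event and that in \eqref{crit}, formula \eqref{resolv} and the resolvent identity between $z$ and $z'$ show that $0$ is good. Thus $\P[i\text{ is bad}]\le2p_0$ if $L_0$ is large.

From now on, the energy is $z'$ and $s=1/\log L$. Fix $y\in\Z^d$, and let
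$$
Y_i=\max_{u\in B(i,L)}|G(u,y)|,\qquad Z_i=\max_{u\in B(i,3L)}|G(u,y)|.
$$
By \eqref{apriori} and Jensen's inequality, $\E[Y_i^s]\le C$. If $i$ is good and $|i-y|>2L$, then \eqref{resolv} gives $Y_i\le L^{12d-K}Z_i$. In all cases $Y_i\le Z_i$. We claim that
\begin{equation}\label{decouple}
\E\big[Z_i^s\,\1_{\{i\text{ is bad}\}}\big]\le C\sqrt{p_0}\ \E[Z_i^s],
\end{equation}
with $C$ independent of $K$ and $p_0$.

Freeze the potential outside $Q=B(i,3L)$, and write $\E_Q$ for the average over the potential in $Q$. By Markov's inequality and (H), there is a configuration $V'$ in $Q$ with $\max_Q|V'|\le L^C$ for which the corresponding value $Z_i'$ satisfies $(Z_i')^s\le3\E_Q[Z_i^s]$. The identity $G=G'+G(V'-V)G'$ gives $Z_i\le\Gamma Z_i'$, where
$$
\Gamma=1+\Big(L^C+\max_Q|V|\Big)\sum_{u,w\in Q}|G(u,w)|.
$$
By (H) and \eqref{apriori}, $\E_Q[\Gamma^c]\le L^C$, and hence $\E_Q[\Gamma^{2s}]\le C$. The event that $i$ is bad depends only on the potential in $Q$, so the Cauchy--Schwarz inequality gives \eqref{decouple}.

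For $|i-y|>2L$, we have thus shown that
$$
\E[Y_i^s]\le5^d\big(e^{12d-K}+C\sqrt{p_0}\big)\max_{j\in L\Z^d,\ |j-i|\le2L}\E[Y_j^s].
$$
Choose $K$ and $p_0$ so that the prefactor is at most $1/2$. Iterating, we get $\E[|G(0,y)|^s]\le C2^{-|y|/2L}$. Interpolation with the moment of order $3/4$ yields $\E[|G(0,y)|^{1/2}]\le C2^{-|y|/6L}$, as desired.
\end{proof}

\section{Quenched and annealed decay}\label{s:comp}

This section proves part (1) of Theorem~\ref{t:loc}. The lower bound is Jensen's inequality applied to \eqref{defxi}. For the upper bound, we need the following inequality of Reimer \cite{rei}, extended to continuous variables in \cite{agh}. Consider finitely many independent real variables and a Borel event $\mcl E$. A set of coordinates is a \emph{witness} for $\mcl E$ at $V$ if every configuration that agrees with $V$ on this set lies in $\mcl E$. Then the probability that $\mcl E$ has two disjoint witnesses is at most $\P[\mcl E]^2$.

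We write $a(0,S)=\min_{y\in S}a(0,y)$.

\begin{lem}\label{l:reimer}
Let $z\in U$, $\xi=\xi(z)$ and $\kappa=\log^2\xi$. For every non-empty $S\subseteq B_\xi$ and $t\ge0$,
\begin{equation}\label{square}
\P[a(0,S)\ge2t+30\kappa]\le\P[a(0,S)\ge t]^2+Ce^{-c\kappa}.
\end{equation}
\end{lem}

\begin{proof}
We may assume that $\xi$ is large. By Lemma~\ref{l:finite}, it suffices to prove the inequality in $\Lambda=B_{\xi^3}$, with $24$ in place of $30$. In this proof, all operators, sites and edges are those of $\Lambda$. Let $\mcl N$ be the event that $a$ is a $\kappa$-metric on $\Lambda$.

Take $V\in\mcl N$, and let $\varphi=a(0,\cdot)$. This function varies by at most $2\kappa$ along an edge, and
\begin{equation}\label{lip}
|G(u,w)|\le e^{\kappa-|\varphi(u)-\varphi(w)|}.
\end{equation}
Let $t_0\ge\kappa$ and $t_3=t_0+t+11\kappa$, and assume that $\varphi>t_3$ on $S$. Put $t_1=t_0+3\kappa$, $t_2=t_3-3\kappa$ and $D_j=\{\varphi\le t_j\}$. We claim that the layer $A=D_3\setminus D_0$ is a witness for
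$$
\mcl E=\{a(0,S)\ge t\}\cup\mcl N^c.
$$

Let $V'\in\mcl N$ agree with $V$ on $A$, and let $G'$ be its Green function. For $y\in S$, set $f=G'(0,\cdot)$ and $g=G'(\cdot,y)$. These functions are bounded by $e^\kappa$. Since $0\in D_0$ and $y\notin D_3$, both are annihilated by $H-z$ at the sites of $A$. Hence
$$
(H-z)(\1_Ag)=r_0+r_3,
$$
where $r_j$ is supported on the endpoints of the edges leaving $D_j$, and $|r_j|\le2de^\kappa$. So $\1_Ag=g_0+g_3$, with $g_j=Gr_j$.

The edges leaving $D_1$ have both endpoints in $A$. Moreover, $f$ and $g_0$ are annihilated by $H-z$ on $D_2\setminus D_1$. By \eqref{green},
$$
G'(0,y)=\W_{D_1}(f,g)=\W_{D_1}(f,g_0)+\W_{D_1}(f,g_3)=\W_{D_2}(f,g_0)+\W_{D_1}(f,g_3).
$$
In the last two terms, $G$ is only evaluated between sites whose values of $\varphi$ differ by at least $t_3-t_0-7\kappa$. By \eqref{lip},
$$
|G'(0,y)|\le C|\Lambda|^2e^{10\kappa-(t_3-t_0)}\le e^{-t},
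$$
which proves the claim.

If $V\in\mcl N$ and $a(0,S)\ge2t+24\kappa$, then the choices $t_0=\kappa$ and $t_0=t+12\kappa$ give two disjoint witnesses. Reimer's inequality and \eqref{kmetric} finish the proof.
\end{proof}

\begin{proof}[Proof of the upper bound in part (1) of Theorem~\ref{t:loc}]
Suppose that it fails. Then for each integer $N$ there is $z\in U$ such that $\alpha_z(e_1)>N\xi^{-1/N}$, where $\xi=\xi(z)$. Since $\alpha_z(e_1)\le C$, we have $\log\xi\ge N$ for large $N$. We will verify \eqref{crit} at a scale much smaller than $\xi$. We keep the notation $\kappa=\log^2\xi$.

\emph{Step 1: choice of a scale.} In this proof, $\ell$ and $T$ denote powers of two. The function $M(n)=m(ne_1)+C_0$ is subadditive, and $\xi^{-1/N}\ell\le M(\ell)\le C\ell$. Let $\vartheta=N^{-1/2}$, and let $L_*$ maximize $M(\ell)\ell^{\vartheta-1}$ over $1\le\ell\le\sqrt\xi$. Comparing with the largest such $\ell$ gives
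$$
CL_*^\vartheta\ge\xi^{-\vartheta^2}(\sqrt\xi/2)^\vartheta,
$$
so that $L_*\ge\xi^{1/3}$ for large $N$. Set
$$
L=2^{-\lfloor N^{1/4}\rfloor}L_*,\qquad h=M(L_*)L/L_*.
$$
Then $L\ge\xi^{1/4}$, $h\ge\xi^{1/5}$, $L_*/L\to\infty$ and $(L_*/L)^\vartheta\to1$. Subadditivity and maximality give, uniformly over $\ell\le L_*$,
\begin{equation}\label{scale}
\frac\ell L\le\frac{M(\ell)}h\le(1+o(1))\Big(\frac\ell L\Big)^{1-\vartheta}.
\end{equation}

\emph{Step 2: moments.} Let $X=a(0,\ell e_1)$ with $\ell\le L_*$, and $t=8\E[X_+]+30\kappa$. Then $\P[X\ge t]\le1/8$, and induction in \eqref{square} gives
$$
\P[X\ge3^jt]\le8^{-2^j}+Ce^{-c\kappa}\qquad(j\ge0).
$$
The last term is smaller than any power of $1/\xi$. We use this bound for values of $X$ up to $\xi^2$. Beyond, \eqref{mean} gives $\E[X^p\1_{\{X>\xi^2\}}]\le\xi^{-2p}\E[X^{2p}]\le C_p$. With $p=10d$, we obtain
\begin{equation}\label{moments}
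\|a(0,\ell e_1)\|_{L^p}\le C(M(\ell)+\kappa).
\end{equation}

\emph{Step 3: a scaling limit.} For $x,y\in\R^d$, let $\rho_N(x,y)=a(\lfloor Lx\rfloor,\lfloor Ly\rfloor)/h$. Fix $T\ge1$ and $\eps\in(0,1]$. For $\ell\le TL$, consider the maximum of $|a|$ over pairs of adjacent points of the grid $\ell\Z^d$ in $B_{3TL}$. By \eqref{scale} and \eqref{moments}, its mean is at most
$$
C(TL/\ell)^{1/10}\big(Th\,(\ell/TL)^{1/2}+\kappa\big).
$$
Two sites of $B_{TL}$ at distance at most $\eps TL+1$ are joined by a chain that uses $O(1)$ such pairs for each $\ell\le\eps TL$. With probability tending to $1$, $a$ is a $\kappa$-metric on $B_\xi$, and the error made along the chain is then $O(\kappa\log\xi)=o(h)$. On this event,
\begin{equation}\label{modulus}
\sup\{\rho_N(x,y):|x|,|y|\le T,\ |x-y|\le\eps T\}
\end{equation}
is thus bounded by a random variable with mean at most $C\eps^{1/3}T+o(1)$.

Along a subsequence, $\rho_N$ therefore converges in law, locally uniformly, to a continuous random pseudo-metric $\rho$ on $\R^d$. Its law is invariant under translations and under the symmetries of the lattice. The supremum \eqref{modulus} for $\rho$ has mean at most $C\eps^{1/3}T$. By \eqref{scale} and \eqref{moments}, $\E[\rho(0,Te_1)]=T$.

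By Kingman's theorem, for rational $x$, $\rho(0,Tx)/T$ converges in $L^1$ to a possibly random limit $\beta(x)$ as $T\to\infty$. By the triangle inequality, this limit is unchanged when $\rho$ is translated. Stationarity then shows that $\rho(Tx,Ty)/T\to\beta(y-x)$ in $L^1$ for rational $x,y$. It follows that $\beta$ extends to a random semi-norm, with $\E[\beta(e_1)]=1$. By the bound on \eqref{modulus}, the convergence is locally uniform in probability.

\emph{Step 4: $\beta$ is a norm.} Let $S\subseteq\R^d$ be a closed ball. Apply \eqref{square} to $\{\lfloor TLx\rfloor:x\in S\}$, and let $N$ and then $T$ tend to infinity. Since $\kappa=o(h)$, we get, for every $t>0$,
$$
\P\big[\min_S\beta>3t\big]\le\P\big[\min_S\beta\ge t\big]^2.
$$
Letting $t$ tend to $0$, we find that $\P[\min_S\beta>0]$ is $0$ or $1$. A closed set is determined by the rational closed balls it meets, so the kernel of $\beta$ is deterministic. This subspace is invariant under the symmetries of the lattice, and it is not $\R^d$. Hence $\beta$ is almost surely a norm.

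We can now fix $\delta>0$ and $T$ such that, with probability larger than $1-p_0$, one has $\rho(x,y)>\delta$ whenever $|x|\le T$ and $2T\le|y|\le3T$. The same holds for $\rho_N$ when $N$ is large in the subsequence. Since $e^{-\delta h}\le(TL)^{-K}$, condition \eqref{crit} holds at scale $TL$. Proposition~\ref{p:crit} gives $\xi\le CTL\le CT\sqrt\xi$, a contradiction.
\end{proof}

\section{Rate of convergence}\label{s:rate}

We now make the shape theorem quantitative at distances larger than a power of $\xi$. The exponents are not optimized.

\begin{prop}\label{p:rate}
If $z\in U$ and $|x|\ge\xi(z)^{2000}$, then
$$
\P\big[|a(0,x)-\alpha_z(x)|>|x|^{4/5}\big]\le Ce^{-|x|^c}.
$$
\end{prop}

\begin{proof}
Let $n=|x|$ be large and $q=n^{1/1000}$. In the first two steps, we only assume that $\xi(z)\le q$. Let $\mcl N$ be the event that $a$ is a $q$-metric on $B_{n^2}$ and that
\begin{equation}\label{lower}
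a(u,w)\ge|u-w|/q-q\qquad\text{for all }u,w\in B_{n^2}.
\end{equation}
By \eqref{kmetric} and \eqref{defxi}, $\P[\mcl N^c]\le Ce^{-cq}$.

\emph{Step 1: approximate geodesics.} Let $V\in\mcl N$, and let $\ell\in[n^{1/4},n]$ be an integer. Start from $x_0=0$. As long as $|x_i-x|>\ell$, apply \eqref{green} to $G(x_i,\cdot)$ and $G(\cdot,x)$ on $B(x_i,\ell)$, and keep the largest boundary term. This gives a site $x_{i+1}$ with $|x_{i+1}-x_i|=\ell$ and
$$
a(x_i,x_{i+1})+a(x_{i+1},x)\le a(x_i,x)+3q.
$$
By \eqref{lower}, $a(x_i,x)$ decreases by at least $\ell/2q$ at each step. It is initially at most $Cqn$. So the points remain in $B_{Cq^2n}$, and the procedure stops. Adding $x$ as a last point $x_k$, we get
\begin{equation}\label{skeleton}
k\le Cq^2n/\ell,\qquad\sum_{i<k}a(x_i,x_{i+1})\le a(0,x)+3qk.
\end{equation}
Since $a(\cdot,x)$ varies by $O(q^4\ell)$ on a box of side $O(q^3\ell)$, such a box contains $O(q^5)$ of the points $x_i$.

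\emph{Step 2: concentration.} Let $V'\in\mcl N$ be another potential, with associated $G'$ and $a'$. If $V=V'$ on $D=B(x_i,q^3\ell)$, then \eqref{green} and \eqref{lower} give
$$
|G'(x_i,x_{i+1})-G(x_i,x_{i+1})|=|\W_D(G(x_i,\cdot),G'(\cdot,x_{i+1}))|\le e^{-q^2\ell/2}.
$$
Since $|G(x_i,x_{i+1})|\ge e^{-Cq\ell}$, this implies $a'(x_i,x_{i+1})\le a(x_i,x_{i+1})+1$. If $V\ne V'$ on $D$, we still have $a'(x_i,x_{i+1})\le Cq\ell$.

Tile $\Z^d$ by blocks of side $\lceil q^3\ell\rceil$. Let $J(V)$ be the set of blocks that meet some $B(x_i,q^3\ell)$, so that $|J(V)|\le Ck$. By Step~1,
$$
a'(0,x)\le a(0,x)+5qk+Cq^6\ell\ \big|\{\text{blocks of }J(V)\text{ on which }V\ne V'\}\big|.
$$
Take $\ell=\lfloor n^{1/3}\rfloor$, so that $qk\le Cq^3n^{2/3}$ and $q^6\ell\sqrt k\le Cq^7n^{2/3}$. For $r\in\R$, let
$$
\mcl A=\mcl N\cap\{a(0,x)\le r\},\qquad\mcl A'=\mcl N\cap\{a(0,x)\ge r+q^8n^{2/3}\}.
$$
Each $V\in\mcl A$ differs from every $V'\in\mcl A'$ on at least $cq|J(V)|^{1/2}$ blocks of $J(V)$. Regard each block meeting $B_{n^2}$ as one coordinate, and the rest of the potential as one more. Then $V$ is at convex distance at least $cq$ from $\mcl A'$.

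Talagrand's inequality \cite[Theorem~4.1.1]{tal} states that the set of points at convex distance at least $t$ from $\mcl A'$ has probability at most $e^{-t^2/4}/\P[\mcl A']$. Hence $\P[\mcl A]\,\P[\mcl A']\le e^{-cq^2}$. This gives concentration around a median, and then around the mean by \eqref{mean}:
\begin{equation}\label{conc}
\P\big[|a(0,x)-m(x)|>q^9n^{2/3}\big]\le Ce^{-cq}.
\end{equation}

\emph{Step 3: the mean.} Assume now that $n\ge\xi(z)^{2000}$ and that $x=2x'$ with $x'\in\Z^d$. Take $\ell=\lfloor n^{3/4}\rfloor$. Estimate \eqref{conc} also applies at distance $\ell$. So there is a potential in $\mcl N$ for which $a(0,x)\le m(x)+q^9n^{2/3}$, and for which $a(u,u+y)\ge m(y)-q^9\ell^{2/3}$ whenever $u\in B_{n^2}$ and $|y|=\ell$. The increments $y_i=x_{i+1}-x_i$ in \eqref{skeleton} then satisfy
$$
\sum_{i<k}y_i=x,\qquad\sum_{i<k}m(y_i)\le m(x)+Cq^{11}n^{3/4},
$$
where the last increment contributes $O(\ell)$ to the error.

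Consider the polytope of vectors $(\lambda_i)\in[0,1]^k$ such that
$$
\sum_i\lambda_i\,(y_i,m(y_i))=\frac12\sum_i(y_i,m(y_i))\quad\text{in }\R^{d+1}.
$$
It is non-empty, and a vertex has at most $d+1$ coordinates outside $\{0,1\}$. Keep the indices with $\lambda_i=1$. Their increments add up to $x'+O(\ell)$, so \eqref{mean} gives $m(x')\le\frac12\sum_im(y_i)+C\ell+Ck$. We have shown that
$$
2m(x')\le m(2x')+C|x'|^{0.77}.
$$
For any $x$ as in the statement, apply this to $x'=2^jx$, divide by $2^{j+1}$ and sum over $j\ge0$. We get $m(x)\le\alpha_z(x)+C|x|^{0.77}$. With \eqref{deftd} and \eqref{conc}, this proves the proposition.
\end{proof}

\section{Continuity in the energy}\label{s:cont}

\begin{proof}[Proof of part (2) of Theorem~\ref{t:shape}]
Let $z,z'\in U$ be distinct and close, and let $n=\lfloor|z-z'|^{-1/14d}\rfloor$. Fix a small constant $b>0$. If both $\xi(z)$ and $\xi(z')$ exceed $n^b$, then part (1) of Theorem~\ref{t:loc} bounds $\alpha_z$ and $\alpha_{z'}$ by $Cn^{-c}|\cdot|$, and we are done.

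Otherwise, say $\xi(z)\le n^b$. By \eqref{defxi}, condition \eqref{crit} holds at $L=\lceil n^{2b}\rceil$. If $b$ is small enough, Proposition~\ref{p:crit} gives $\xi(z),\xi(z')\le n^{1/2000}$. Let $\Lambda=B_{n^3}$. By \eqref{glue}, with probability at least $1-Cn^{-d}$,
$$
|G_z^\Lambda(u,w)G_z^\Lambda(w,y)|\le n^{10d}|G_z^\Lambda(u,y)|\qquad\text{for all }u,w,y\in\Lambda.
$$
On this event, $|(G_z^\Lambda)^{j+1}(u,y)|\le(Cn^{13d})^j|G_z^\Lambda(u,y)|$. The Neumann series
$$
G_{z'}^\Lambda=\sum_{j\ge0}(z'-z)^j(G_z^\Lambda)^{j+1}
$$
then shows that $|a_{z'}^\Lambda-a_z^\Lambda|\le1$.

For a given $x\in\Z^d$ with $|x|=n$, this event intersects those on which the estimates of Lemma~\ref{l:finite} and Proposition~\ref{p:rate} hold at $z$ and at $z'$. Therefore $|\alpha_z(x)-\alpha_{z'}(x)|\le3n^{4/5}$. As both semi-norms are bounded by $C|\cdot|$, we get $|\alpha_z-\alpha_{z'}|\le Cn^{-1/5}|\cdot|$ on $\R^d$.

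Thus $z\mapsto\alpha_z$ is H\"older continuous on $U$. For real $E$, we define $\alpha_E$ as its continuous extension.
\end{proof}

\begin{proof}[Proof of parts (2) and (3) of Theorem~\ref{t:loc}]
Part (2) follows from part (1) and the continuity of $\alpha$. The same argument shows that $\xi$ is bounded in a neighbourhood, within the upper half-plane, of any compact subset of $\mcl L$.

Let $E\in\mcl L$. As in Lemma~\ref{l:finite}, $\E[|G_z(x,y)-G_z^{B_R}(x,y)|^{1/4}]$ tends to $0$ as $R\to\infty$, uniformly for $z$ near $E$. For fixed $R$, $G_{E+i\eta}^{B_R}$ converges almost surely as $\eta\downarrow0$. So $E$ is regular, and part (3) follows by passing to the limit in Proposition~\ref{p:rate}.
\end{proof}

\begin{proof}[Proof of part (1) of Theorem~\ref{t:shape}]
By Proposition~\ref{p:shape}, we only need to check that $\td\alpha_E=\alpha_E$ for regular real $E$. For $E\in\mcl L$, this follows from part (3) of Theorem~\ref{t:loc}.

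Let $E\notin\mcl L$, so that $\alpha_E=0$. If $\td\alpha_E$ were a norm, then \eqref{unif} would imply \eqref{crit} at $z=E$ for large $L$. By Proposition~\ref{p:crit}, $\xi$ would be bounded near $E$, a contradiction. Hence $\td\alpha_E=0$.
\end{proof}

\section{Eigenfunctions and wave packets}\label{s:eig}

We pass from fixed energies to eigenvalues by the method of \cite{sw}, using two known facts. First, the eigenvalues of $H$ are almost surely simple \cite{jl}. Second, let $\mu_w$ be the spectral measure of $\delta_w$. If a random Borel set $\mcl B\subseteq\R$ depends measurably on $(V(u))_{u\ne w}$ only, then
\begin{equation}\label{average}
\E[\mu_w(\mcl B)]\le C\,\E[\mathrm{Leb}(\mcl B)],
\end{equation}
see \cite{sw}.

By \eqref{schur}, the ratio $G_z(x,w)/G_z(w,w)$ does not depend on $V(w)$. Let $\phi_{w,E}(x)$ be its limit along $z=E+i\eta$, $\eta\downarrow0$, when this exists. The operators $-i\eta G_{E+i\eta}$ converge strongly to $\1_{\{E\}}(H)$. So if $E$ is a simple eigenvalue with eigenfunction $\psi$, and $\psi(w)\ne0$, then
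\begin{equation}\label{ratio}
\phi_{w,E}(x)=\psi(x)/\psi(w)\qquad\text{for all }x.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t:eig}]
Consider the following property of an energy $E$: the function $\phi_{w,E}$ is everywhere defined and non-zero, and $-\log|\phi_{w,E}(x)|-\alpha_E(x)$ is $o(|x|)$, and is $O(|x|^{4/5})$ if $E\in\mcl L$. Let $\mcl B_w$ be the set of energies where it fails.

By Theorem~\ref{t:shape}, part (3) of Theorem~\ref{t:loc} and the Borel--Cantelli lemma, $\P[E\in\mcl B_w]=0$ for almost every $E$. By Fubini's theorem and \eqref{average}, $\mu_w(\mcl B_w)=0$ for all $w$, almost surely. Given an eigenfunction $\psi$ with eigenvalue $E$, choose $w$ with $\psi(w)\ne0$. Then $\mu_w(\{E\})>0$, so $E\notin\mcl B_w$, and \eqref{ratio} gives the result.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:wave}]
Constants may now depend on $I$. Write $\alpha_I(x)$ for the infimum in the statement, and $F(x)$ for the supremum over $t$. Since the spectrum in $I$ is simple and pure point,
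\begin{equation}\label{sandwich}
\sup_\psi|\psi(0)\psi(x)|\le F(x)\le\sum_\psi|\psi(0)\psi(x)|,
\end{equation}
where $\psi$ runs over an orthonormal family of eigenfunctions with eigenvalues in $I$. The first inequality comes from averaging in time against $e^{itE}$.

These eigenvalues are dense in $I\cap\Sigma$. By continuity, for every $\eps>0$ there are finitely many of them, $E_1,\ldots,E_k$, such that $\min_j\alpha_{E_j}\le\alpha_I+\eps|\cdot|$. Theorem~\ref{t:eig} thus gives $-\log F(x)\le\alpha_I(x)+o(|x|)$.

For the converse, let $w,x\in\Z^d$ and $r=1+|w|+|x|$. Let $\mcl B_{w,x}$ be the set of $E\in I$ such that, for $y=0$ or $y=x$, the limit $\phi_{w,E}(y)$ exists and
$$
|\phi_{w,E}(y)|>\exp\big(-\alpha_E(y-w)+3r^{4/5}\big).
$$
For almost every $E\in I$, one has $\P[E\in\mcl B_{w,x}]\le Ce^{-r^c}$. Indeed, we bound $G_E(w,w)$ from below by \eqref{near}. We bound $G_E(y,w)$ from above by part (3) of Theorem~\ref{t:loc} if $|y-w|\ge\sqrt r$, and by \eqref{apriori} otherwise. By \eqref{average} and the Borel--Cantelli lemma, almost surely, for all large $|x|$ and all $w$,
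$$
\mu_w(\mcl B_{w,x})\le r^{-2d}.
$$

To each normalized $\psi$ we can attach a site $w$ with $|\psi(w)|^2\ge c(1+|w|)^{-d-1}$. This exceeds $r^{-2d}$ when $|x|$ is large, so the eigenvalue $E$ of $\psi$ is not in $\mcl B_{w,x}$. By \eqref{ratio},
$$
|\psi(0)\psi(x)|\le|\psi(w)|^2\exp\big(-\alpha_E(w)-\alpha_E(x-w)+6r^{4/5}\big).
$$
Now $\alpha_E(w)+\alpha_E(x-w)\ge\max(\alpha_I(x),c|w|)$, and $\sum_\psi|\psi(w)|^2\le1$. Summing over $\psi$ and $w$ in \eqref{sandwich}, we obtain $F(x)\le\exp(-\alpha_I(x)+C|x|^{4/5})$.
\end{proof}

\section{The strip}\label{s:strip}

We close with the counterpart of Theorem~\ref{t:eig} for the restriction of $H$ to $\Z\times\{1,\ldots,W\}$. The transfer matrices at energy $E$ then have Lyapunov exponents $\pm\gamma_1(E),\ldots,\pm\gamma_W(E)$, with $\gamma_1\ge\cdots\ge\gamma_W>0$; see \cite{cl}. It is conjectured in \cite{gs} that no eigenfunction decays faster than the slowest exponent prescribes. Under (H), this follows from Lemma~\ref{l:basic}.

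\begin{prop}
With probability one, every eigenfunction $\psi$ on the strip, with eigenvalue $E$, satisfies $-|n|^{-1}\log|\psi(n,j)|\to\gamma_W(E)$ as $|n|\to\infty$, for each $j$.
\end{prop}

\begin{proof}
For almost every $E$, the Green functions of the strip and of the two half-strips $\{\pm n\ge1\}$ almost surely have finite boundary values. Fix such an $E$. By the Schur complement formula, the block of $G_E$ on the slice $\{n=0\}$ is invertible. The $W$ functions $G_E(\cdot,(0,i))$ are thus linearly independent solutions on $\{n\ge1\}$. They grow at most polynomially, by \eqref{apriori}.

By Oseledets' theorem, they span the stable subspace. The maximum of their moduli over the slices $n$ and $n+1$ is therefore $\exp(-\gamma_W(E)n+o(n))$. By Lemma~\ref{l:basic} and the Borel--Cantelli lemma, the values of $a_E$ between the slice $0$ and the slices $n,n+1$ differ from one another by $O(\log n)$. So every entry decays at the rate $\gamma_W(E)$. The same holds as $n\to-\infty$, and from any starting slice. We conclude as in the proof of Theorem~\ref{t:eig}, since \eqref{average} and the simplicity of eigenvalues \cite{jl} also hold on the strip.
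\end{proof}

\end{document}
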